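\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\bt}{\mathbf{t}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
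\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmBB}{Theorem B$'$}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[A K\"unneth formula for fibre bundles]{A K\"unneth formula for the Gromov--Witten theory of fibre bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P\to B$ be a fibre bundle of smooth projective varieties with fibre $F$, whose structure group is connected and reductive with torsion-free fundamental group. We express the Gromov--Witten classes of $P$, in every genus and for all constraints, through those of $B$ and $F$, the characteristic classes of the bundle, and genus zero data attached to the action on $F$. No positivity or semisimplicity is assumed. After a change of variables, the cohomological field theory of $P$ lies in the Givental orbit of that of $B\times F$. In particular the two big quantum cohomology rings become isomorphic.
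\end{abstract}

\maketitle

\section{Introduction}

The Gromov--Witten classes of a smooth complex projective variety $X$ are the maps
$$\Omega^X_{g,n}:H^*(X)^{\otimes n}\to H^*(\Mbar_{g,n})$$
obtained by pushing forward the virtual classes of the moduli spaces of stable maps and summing over curve classes with formal weights. They form a cohomological field theory (CohFT). So do their shifts
$$\Omega^X_{\tau,g,n}=\sum_{j\geq0}\frac1{j!}\,(\Mbar_{g,n+j}\to\Mbar_{g,n})_*\,\Omega^X_{g,n+j}(\,\cdot\,,\tau,\dots,\tau),\qquad \tau\in H^*(X),$$
and $\Omega^X_{\tau,0,3}$ is the big quantum product $*_\tau$.

For a product of two varieties one has the K\"unneth formula $\Omega^{B\times F}=\Omega^B\otimes\Omega^F$ \cite{RT,KM1,Be2}. In a non-trivial fibration even the cup product need not split, and Hyvrier \cite{H} raised the problem of relating the invariants of the total space to those of the base and the fibre. Following a suggestion of Lalonde and McDuff \cite{LM}, he proved a product formula for the genus zero invariants of a Hamiltonian fibration whose constraints leave finitely many curves in the base. See \cite{BPX} for later developments.

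A general invariant involves positive-dimensional families of curves in the base. Such invariants have been studied for particular fibres. Maulik and Pandharipande \cite{MP} treated split $\PP^1$-bundles. Split toric bundles were treated in genus zero by Brown \cite{Br} (see also \cite{LLW}) and in all genera by Coates, Givental and Tseng \cite{CGT}. There are genus zero mirror theorems for split flag bundles \cite{Oh} and for non-split toric bundles \cite{Ko}. Fan \cite{Fa} showed that the invariants of a projective bundle depend only on the base and the Chern classes. The result closest to ours is that of Iritani and Koto \cite{IK}, who decomposed the genus zero theory of an arbitrary projective bundle into copies of the theory of the base. All of these use the particular geometry of the fibre. Here we allow any fibre, any genus and any constraints.

\medskip
\noindent\textbf{Fibre bundles.} Let $G$ be a connected complex reductive group with $\pi_1(G)$ torsion-free. Examples are tori, general linear groups, simply connected groups, and their products. Let $G$ act on a smooth projective variety $F$. For a principal $G$-bundle $E$ over a smooth projective variety $B$, put
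$$\pi:P=E\times_GF\to B.$$
This is a Hamiltonian fibration. Write $H=H^*(F;\Q)$. The action is equivariantly formal, and we fix an $H^*(BG)$-linear isometry $H^*_G(F)\cong H^*(BG)\otimes H$. It identifies $H^*(P)$ with $\HH=H^*(B)\otimes H$.

Let $\K$ be the field of series $\sum c_iq^{\lambda_i}$ with $c_i\in\C$ and real $\lambda_i\to\infty$. Fix $\omega\in H^2_G(F;\R)$, a positive real combination of Chern classes of ample $G$-linearized line bundles. A curve class $\alpha$ in $P$ receives the weight $q^{\omega(\alpha)}Q^{\pi_*\alpha}$, where $Q$ is the Novikov variable of $B$. For generic $\omega$ these weights distinguish curve classes up to torsion. We always assume that there is at least one marked point.

\medskip
\noindent\textbf{Product formula.} Counting sections of $C\times F\to C$ defines classes $\A^0_{g,n}(a_1,\dots,a_n)$, for $a_i\in H$, on the stack of prestable curves. On stable curves they are the Gromov--Witten classes of $F$. In Section \ref{sec:op} we define two kinds of operators on such classes. In both, $t$ stands for the characteristic classes of the bundle at a point of the curve, and $z$ for the cotangent class at that point. If $\theta(t,z)$ takes values in $H$, then $\hat\theta$ inserts $\theta$ at an additional point and integrates over its position. If $r(t,z)$ takes values in $\End(H)$, then $\hat r$ is Givental's operator, which acts at the marked points and at the nodes. Let $\overline\pi:\Mbar_{g,n}(P,\alpha)\to\Mbar_{g,n}(B,\pi_*\alpha)$ be the map induced by $\pi$.

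\begin{thmA}
There are a class $\ell\in H^2(BG)\otimes H_\K$ and power series $r(t,z)$ and $\theta(t,z)$, depending only on the $G$-variety $F$, such that for all $B$, $E$, $g$, $n$, $\beta$ and all $a_1,\dots,a_n\in H$,
\begin{multline*}
\sum_{\pi_*\alpha=\beta}q^{\omega(\alpha)}\,\overline\pi_*\Big(\prod_i ev_i^*a_i\cap[\Mbar_{g,n}(P,\alpha)]^{\vir}\Big)\\
=\big(e^{\hat\ell}\,e^{\hat r+\hat\theta}\A^0\big)(a_1,\dots,a_n)\cap[\Mbar_{g,n}(B,\beta)]^{\vir}.
\end{multline*}
\end{thmA}

The class $\ell$ is a logarithm of the Seidel representation $\pi_1(G)\to QH^*(F)^\times$ of \cite{Se}. It can be taken to be zero if $G$ is simply connected. The series $r$ and $\theta$ are computed recursively from genus zero data.

The operator $\hat r+\hat\theta$ raises degrees, so its exponential is a finite sum on each moduli space. The operator $\hat\ell$ does not. We prove instead that $e^{s\hat\ell}$ produces exponential polynomials in $s$, and we evaluate them at $s=1$ (Section \ref{sec:exp}). This extends the familiar use of the divisor equation to shift by a class of degree two.

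\medskip
\noindent\textbf{Field theories coupled to bundles.} The left side of Theorem A comes from a system of classes on the stack of curves with a $G$-bundle, compatible with the gluing of nodes. We call any such system a \emph{theory} (Definition \ref{def:theory}). The main step is a rigidity statement for theories, which makes no use of the variety $F$.

\begin{thmB}
On projective families of curves, a theory is determined by its values on trivial bundles and its values on spheres with one or two marked points and a torus bundle.
\end{thmB}

The values on two-pointed spheres are the shift operators of \cite{BMO,Ir}. We prove Theorem B by localization on a space of sections of an auxiliary cone bundle, a device suggested by the localization arguments of \cite{JPPZ,BHPSS}. We then match the values on spheres order by order. This step is in the spirit of the quantum Riemann--Roch theorem \cite{CG} and of Teleman's classification \cite{Te}, although we need no semisimplicity. For field theories on stacks of bundles, see also \cite{FTT}.

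\medskip
\noindent\textbf{Quantum cohomology.} Givental's group acts on CohFTs by $R$-matrices and by translations divisible by $z$ \cite{Gi,Te,PPZ}. Let $\bt$ be the formal generic point of $\HH$, and let $\ell(E)\in H^2(B)\otimes H_\K$ be the value of $\ell$ on the bundle $E$.

\begin{thmC}
There is a series $\tau'\in\HH\otimes\K[[Q,\bt]]$ with the following properties. At $Q=\bt=0$ it lies in $H^{\geq4}(B)\otimes H_\K$ and its Jacobian in $\bt$ is invertible. For $\tau=\tau'-\ell(E)$, the CohFT $\Omega^P_\tau$ is obtained from $\Omega^{B\times F}_{\bt}$ by an element of Givental's group. In particular there is an isomorphism of algebras
$$\big(H^*(P),*_\tau\big)\cong\big(H^*(B\times F),*_{\bt}\big)$$
over $\K[[Q,\bt]]$.
\end{thmC}

The shift by $-\ell(E)$ is understood in the same sense as $e^{\hat\ell}$. Thus the ring structure, which need not split classically, always splits in quantum cohomology after a change of variables.

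\medskip
\noindent\textbf{Applications.} The first statement below extends Fan's theorem to every fibre. The third extends the decomposition of Iritani and Koto to all genera and to all fibres with semisimple quantum cohomology.

\begin{cor}
\begin{enumerate}[{\rm 1)}]
\item The Gromov--Witten classes of $P$ depend on $E$ only through the homomorphism $H^*(BG)\to H^*(B)$.
\item If the big quantum cohomology rings of $B$ and $F$ are generically semisimple, so is that of $P$.
\item If the small quantum cohomology of $F$ is semisimple, then for a suitable $\tau$ the CohFT $\Omega^P_\tau$ lies in the Givental orbit of a direct sum of $\dim H$ rescaled copies of $\Omega^B$.
\end{enumerate}
\end{cor}

\begin{proof}
The bundle enters the right side of Theorem A only through characteristic classes, which gives 1).

For 2), restrict $\bt$ to $H^*(B)\oplus H^*(F)$. The algebra of $B\times F$ is then a tensor product, so its trace form has non-zero discriminant. By Theorem C, a specialization of the discriminant of $P$ is non-zero, and hence so is that discriminant itself.

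For 3), take $\bt=0$. By \cite{Te}, $\Omega^F$ is the transform of a sum of rank one topological field theories by an element of Givental's group. This action commutes with taking the tensor product with $\Omega^B$.
\end{proof}

\begin{rem}
Every Zariski locally trivial bundle with connected reductive structure group is covered. Such a group has a central extension by a torus whose fundamental group is torsion-free. The obstruction to lifting the bundle consists of Brauer classes on $B$ which vanish at the generic point, hence vanish.

Two cases are not covered: bundles for which this obstruction is non-zero, such as non-trivial Severi--Brauer fibrations, and Hamiltonian fibrations which do not come from an algebraic group action. We make no claim about them.
\end{rem}

Section \ref{sec:frame} introduces theories and the operators acting on them, and attaches a theory to $F$. Section \ref{sec:struct} contains the proof of Theorem B and the construction of $e^{\hat\ell}$. Theorem A is proved in Section \ref{sec:pf} and Theorem C in Section \ref{sec:qh}, which ends with an example.

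\section{The framework}\label{sec:frame}

Cohomology has rational coefficients unless stated otherwise, and $H^*$ is the product of the $H^k$. Signs due to odd classes follow the Koszul rule and are not written. We denote by $(\cdot,\cdot)$ the pairing on $H$ and by $\Delta\in H\otimes H$ its inverse. Let $T\subset G$ be a maximal torus, with Lie algebra $\mathfrak t$, cocharacter lattice $\Gamma$ and Weyl group $W$. We regard elements of $H^*(BG)$ as $W$-invariant power series in $t\in\mathfrak t$. The \emph{order} of a monomial in $(t,z)$ is its polynomial degree, which is half its cohomological degree.

A \emph{base} is a smooth, proper, connected Deligne--Mumford stack with projective coarse space. An \emph{alteration} of a base is a generically finite surjection from a smooth projective variety. Pullback along an alteration is injective in cohomology. A \emph{projective family} is a family of marked prestable curves, projective over a base, together with a $G$-bundle.

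\subsection{Curves with bundles}
Let $\Bun$ be the stack of pairs $(C,\E)$, where $C$ is a possibly disconnected prestable curve with a marked point on each connected component, and $\E$ is a $G$-bundle on $C$. It is a smooth Artin stack, locally of finite type. At the marked point $x_i$ we have the cotangent class $\psi_i$ and the characteristic classes of $\E|_{x_i}$, which we write as functions of $t_i$. Two proper morphisms will be used.

The first is the universal curve $u:\mathfrak U\to\Bun$. It carries the usual family with one more marked point, in which a sphere bubbles off when the new point meets a marking or a node. The bundle is pulled back from $C$, and $\psi_{n+1}=c_1(\omega_u(\sum x_i))$.

The second is $\iota:\mathfrak N\to\Bun$, where $\mathfrak N$ classifies pairs $(C,\E)$ together with a node and an ordering of its branches. Normalizing the node gives a family over $\mathfrak N$ with two more marked points, whose cotangent classes we call $\psi$ and $\psi'$. The normal bundle of $\iota$ has Chern class $-\psi-\psi'$.

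\begin{defn}\label{def:theory}
Let $R$ be a $\Q$-algebra. A \emph{theory} over $R$ assigns to $a_1,\dots,a_n\in H$ a class $\A(a_1,\dots,a_n)\in H^*(\Bun;R)$ on the $n$-pointed part of $\Bun$. The assignment is multilinear, even, compatible with relabelling, and satisfies:
\begin{enumerate}[{\rm (T1)}]
\item on a disjoint union of curves, $\A$ is the product of its values on the two parts;
\item $\iota^*\A(a_1,\dots,a_n)=\A(a_1,\dots,a_n,\Delta)$;
\item on the two-pointed sphere with the trivial bundle, over a point, $\A(a,b)=(a,b)$.
\end{enumerate}
\end{defn}

An $H$-valued series $a(t,z)$ inserted at $x_i$ stands for $a(t_i,\psi_i)$.

\subsection{Spheres}
For $\mu\in\Gamma$, consider the universal smooth two-pointed sphere with a $T$-bundle of degree $\mu$. Its base is $BT\times B\Gm$. Put $t=t_1$ and $z=\psi_1$, so that $\psi_2=-z$ and $t_2=t+\mu z$. Define $\Sh_\mu(t,z)\in\End(H)\otimes R[[t,z]]$ by
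$$\A(a,b)=(\Sh_\mu(t,z)a,b).$$
In the same way the one-pointed sphere defines a vector $\V_\mu(t,z)$ by $\A(a)=(a,\V_\mu(t,z))$. We call these series the \emph{sphere data} of $\A$. They are invariant under the simultaneous action of $W$ on $\mu$ and $t$. The three-pointed sphere with the constant bundle $t$ defines a product $*_t$ by $\A(a,b,c)=(a*_tb,c)$. We write $*$ for $*_0$.

\begin{lem}\label{lem:sphere}
For any family with a $T$-bundle $\E$, let $\E(\mu x_1)$ be the twist of $\E$ by the image of $\OO(x_1)$ under $\mu$. Then
\begin{equation}\label{eq:hecke}
\A_{\E(\mu x_1)}(a_1,a_2,\dots)=\A_{\E}\big(\Sh_\mu(t_1-\mu\psi_1,\psi_1)a_1,a_2,\dots\big),
\end{equation}
where $t_1$ refers to $\E$. Moreover
\begin{align}
\Sh_{\mu+\nu}(t,z)&=\Sh_\nu(t+\mu z,z)\,\Sh_\mu(t,z),\label{eq:cocycle}\\
\Sh_\mu(t,z)^*&=\Sh_\mu(t+\mu z,-z),\label{eq:adj}\\
\V_\mu(t,z)&=\Sh_\mu(t,z)^*\,\V_0(t+\mu z,z),\label{eq:vac}\\
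\Sh_\mu(t,0)(a*_tb)&=\Sh_\mu(t,0)a*_tb.\label{eq:lin}
\end{align}
\end{lem}

\begin{proof}
Blow up $x_1\times\{0\}$ in $C\times\mathbb A^1$, and twist $\E$ along the strict transform of $x_1\times\mathbb A^1$. The general fibre is $(C,\E(\mu x_1))$. The special fibre is $(C,\E)$ with a two-pointed sphere of degree $\mu$ glued at $x_1$. Homotopy invariance, (T1) and (T2) give \eqref{eq:hecke}.

Applied to spheres, \eqref{eq:hecke} gives \eqref{eq:cocycle} and \eqref{eq:vac}. Exchanging the two markings gives \eqref{eq:adj}. On a fixed three-pointed sphere the twists at $x_1$ and at $x_3$ are isomorphic. So \eqref{eq:lin} follows from \eqref{eq:hecke} and \eqref{eq:adj}.
\end{proof}

In particular $S_\mu=\Sh_\mu(0,0)$ is a representation of $\Gamma$, which we call the \emph{Seidel representation}. It factors through $\pi_1(G)$, because $G$-bundles on $\PP^1$ of the same topological type form a connected stack \cite{DS}.

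\subsection{Two kinds of operators}\label{sec:op}
Let $\theta(t,z)$ and $r(t,z)$ be even $W$-invariant power series with values in $H\otimes R$ and $\End(H)\otimes R$ respectively. Assume $r(t,z)^*=-r(t,-z)$. For $a=(a_1,\dots,a_n)$ put
\begin{align*}
(\hat\theta\A)(a)&=u_*\A(a,\theta),\\
(\hat r\A)(a)&=\sum_i\A(a_1,\dots,ra_i,\dots,a_n)-\frac12\,\iota_*\A\Big(a,\frac{r(t,\psi)\otimes1+1\otimes r(t,\psi')}{\psi+\psi'}\,\Delta\Big).
\end{align*}
The condition on $r$ makes the quotient a power series. If $r$ has order $k$ and $\theta$ has order $k+1$, both operators raise the degree by $2k$.

\begin{lem}\label{lem:exp}
Suppose that $r$ and $\theta$ vanish at $t=0$. If $\A$ is a theory over $R$, then $e^{s(\hat r+\hat\theta)}\A$ is a theory over $R[[s]]$, equal to $\A$ on trivial bundles. If $\theta$ has no term of order one, it is polynomial in $s$ in each degree.
\end{lem}

\begin{proof}
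Both operators are linear on collections of classes on $\Bun$, and (T2) is a linear condition. The operator $\hat\theta$ preserves it, because an integral over a nodal curve can be computed on its normalization. For $\hat r$, expand $\iota^*\iota_*$ by the excess intersection formula. The nodes other than the given one contribute the nodal term of the normalized curve. The given node contributes the factor $-\psi-\psi'$ twice, once for each ordering, and this produces the terms of $\hat r$ at the two new markings. So $\hat r$ preserves (T2).

On a disjoint union each operator is the sum of the operators for the two parts, so the exponential preserves (T1). Both operators vanish on trivial bundles, which gives (T3). The last statement holds because $\hat r+\hat\theta$ then raises degrees.
\end{proof}

\subsection{The theory of a $G$-variety}
A \emph{contraction} $C'\to C$ is a morphism of marked prestable curves of the same genus which collapses some trees of rational components and is an isomorphism elsewhere. Let $\mathfrak C$ be the stack of contractions and $\mathfrak M$ the stack of prestable curves. We use the following standard facts (see \cite{Be1,Be2,Co}; they reduce to the case of stabilization by adding auxiliary markings). The map $\mathfrak C\to\mathfrak M$ given by $C'$ is \'etale. The map given by $C$ is flat of relative dimension zero. Under the latter, the smoothing parameter of a node of $C$ pulls back to the product of the parameters of the nodes on the chain above it.

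A \emph{stable section} over $(C,\E)$ is a stable map $f:C'\to\E\times_GF$ which induces a contraction $C'\to C$. Stable sections of class $\sigma\in H_2^G(F;\mathbb Z)$ form a stack $\overline{\mathcal S}_\sigma$, and $p:\overline{\mathcal S}_\sigma\to\Bun$ is proper of Deligne--Mumford type. The derived pushforward of the vertical tangent bundle along $C'$ gives a perfect obstruction theory relative to $\mathfrak C\times_{\mathfrak M}\Bun$. Put
$$\A^F(a_1,\dots,a_n)=\sum_\sigma q^{\omega(\sigma)}\,p_*\Big(\prod_iev_i^*a_i\cap[\overline{\mathcal S}_\sigma]^{\vir}\Big).$$
We use virtual pullbacks \cite{Ma}, their functoriality, and their compatibility with proper pushforward and base change; see \cite{Kh} for these in the Borel--Moore homology of Artin stacks. The sum converges in $\K$ over every open substack of finite type, since there only finitely many classes of bounded $\omega$-degree occur.

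\begin{prop}\label{prop:geom}
$\A^F$ is a theory over $\K$, and $(H_\K,*)$ is the small quantum cohomology of $F$. For every $B$ and $E$, the left side of Theorem A equals
$$\A^F(a_1,\dots,a_n)\cap[\Mbar_{g,n}(B,\beta)]^{\vir},$$
where $\Mbar_{g,n}(B,\beta)$ is mapped to $\Bun$ by pulling back $E$.
\end{prop}

\begin{proof}
Axiom (T1) is clear. By the description of the smoothing parameters, the pullback of $\mathfrak N$ to $\mathfrak C$ is a reduced normal crossing divisor. Its normalization consists of a choice of node on the chain above the given node. Cutting $C'$ there identifies the normalization with the stack of contractions onto the normalized curve. The normalization sequence identifies the obstruction theories, as in the proof of the splitting axiom in \cite{Be1}. Hence $\iota^*\A^F$ is obtained from the normalized curve by inserting the equivariant diagonal of $F$. This diagonal is $\Delta$, because our trivialization of $H_G^*(F)$ is an isometry. This proves (T2).

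By the proof of \eqref{eq:cocycle}, the operator $\Sh_0(0,0)$ is idempotent. The constant sections contribute the identity to it, and all other sections contribute positive powers of $q$. So it is the identity, which is (T3).

A stable map to $P$ is the same as a stable map $C\to B$ together with a stable section over it. Thus $\bigsqcup_\alpha\Mbar_{g,n}(P,\alpha)$ maps to $\mathfrak C\times_{\mathfrak M}\Mbar_{g,n}(B,\beta)$. A contraction does not change the cohomology of a bundle pulled back from $C$. Therefore the virtual class of the latter stack, relative to the curve $C'$, is the flat pullback of $[\Mbar_{g,n}(B,\beta)]^{\vir}$. The exact sequence
$$0\to T_{P/B}\to T_P\to\pi^*T_B\to0$$
gives a compatible triple of obstruction theories. Functoriality of virtual pullbacks and base change now give the formula. Taking for $B$ a point identifies $*$ with the quantum product.
\end{proof}

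We let $\A^0$ be the theory whose value on $(C,\E)$ is the value of $\A^F$ on $C$ with the trivial bundle. Its Seidel representation is trivial. By Proposition \ref{prop:geom}, it computes the Gromov--Witten classes of $B\times F$.

\section{Structure theorems}\label{sec:struct}

We prove a more precise form of Theorem B. Fix a theory $\A$ over $R$, a $\Q$-subalgebra $R'\subset R$ and an integer $K\geq0$. Call a cohomology class \emph{good} if its components of degree at most $K$ have coefficients in $R'$. Call a family good if all values of $\A$ on it are good.

\begin{thmBB}
Suppose that the series $\Sh_\mu$ and $\V_0$ are good, and that all projective families with trivial bundle are good. Then all projective families are good.
\end{thmBB}

Theorem B follows by viewing two theories over $\K$ as one theory over $\K\times\K$ and taking for $R'$ the diagonal.

Products of good classes with each other and with rational classes are good. In particular all $\V_\mu$ are good, by \eqref{eq:vac}. Goodness can be checked after an alteration. After a suitable alteration, any projective family is glued from families whose generic fibres are smooth and connected. We call these its \emph{pieces}. By (T1) and (T2), a family is good if its pieces are.

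The same applies to $\Gm$-equivariant families. In bounded degree these are projective families over finite-dimensional approximations to the Borel construction. We write $\lambda$ for the generator of $H^2(B\Gm)$.

\subsection{A space of sections}
Let $C\to S$ be a projective family of curves over a smooth projective variety, with smooth connected generic fibre. Let $V$ be a vector bundle on $C$, and let $\Y^\circ\subset V$ be a closed subvariety which is stable under scaling and contains the zero section $Z_0$. Write $\Y=\Y^\circ\sqcup Z_\infty$ for its closure in the projective completion of $V$. Let $U$ be a non-zero vector bundle on $S$ with a generically injective map to the direct image of $V$. Assume that the resulting sections take values in $\Y^\circ$.

\begin{lem}\label{lem:master}
There are a base $Y$ with a $\Gm$-action, an invariant morphism $p:Y\to S$, and an equivariant projective family of stable sections $f:C'\to\Y$ over $Y$, with the following properties.
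\begin{enumerate}[{\rm a)}]
\item $Y$ contains $U$, with its scaling action, as a dense open substack. Over $U$ the family is the given family of sections.
\item There is a dense open set $S^\circ\subset S$ such that, at each point of $Y\setminus U$ over $S^\circ$, the component of $C'$ which is not contracted in $C$ maps to $Z_\infty$.
\item Let $\xi\in H^*_{\Gm}(Y;R)$ be good on every fixed component other than the zero section $S\subset U$. Then, in degrees at most $K$ and modulo $R'$, the class $\xi|_S$ is divisible by the equivariant Euler class of $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Stable maps to the fibres of $\Y\to S$ which induce contractions form a Deligne--Mumford stack $\overline{\mathcal S}$, proper over $S$, with projective coarse space. Take the closure of the graph of $U\to\overline{\mathcal S}$ in the fibre product of $\overline{\mathcal S}$ with the projective completion of $U$. Let $Y$ be an equivariant resolution of this closure which is an isomorphism over $U$. This gives a).

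Let $S^\circ$ be the locus where $C_s$ is smooth and $U_s\to H^0(C_s,V)$ is injective. A point of $Y\setminus U$ over $S^\circ$ is a limit of sections $c_j\sigma_j$, where $c_j\to\infty$ and $\sigma_j$ converges to a non-zero section. At a general point of $C_s$ these sections converge to a point of $Z_\infty$. This gives b).

For c), let $\bar\xi$ be the image in $H^*_{\Gm}(Y)\otimes R/R'$ of a homogeneous component of $\xi$ of degree at most $K$. It vanishes on the fixed components other than $S$. The localization formula gives $\bar\xi|_S=e_{\Gm}(U)\,p_*\bar\xi$.
\end{proof}

Let $Y'\neq S$ be a fixed component. After passing to a finite cover of $\Gm$, the group acts trivially on $Y'$ and acts on the family over it. As in \cite{GP}, each piece of this family is of one of three types. It maps to $Z_0$, or it maps to $Z_\infty$, or it is an \emph{edge}. An edge is a family of smooth spheres, contracted in $C$, which cover orbit closures and are totally ramified over $Z_0$ and $Z_\infty$. Its special points are among these two ramification points. On pieces of the first two types $\Gm$ acts trivially.

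\subsection{Torus bundles}

\begin{prop}\label{prop:torus}
Under the hypotheses of Theorem B$'$, projective families of $T$-bundles are good.
\end{prop}

\begin{proof}
Write $T=\Gm^l$. We show by induction on $j$ that families of $\Gm^j$-bundles $(L_1,\dots,L_j)$ are good. The case $j=0$ is a hypothesis. For $j\geq1$ put $L=L_j$, and let $L\otimes\lambda$ be the bundle $L$ on which $\Gm$ acts with weight one. We prove the following stronger statement by a second induction, on the dimension of the base $S$:
\begin{equation}\label{eq:claim}
\text{the equivariant family }(C,L_1,\dots,L_{j-1},L\otimes\lambda)\text{ is good.}
\end{equation}

We may assume that $S$ is a variety and that the generic fibre is smooth and connected. By \eqref{eq:hecke}, applied with $\pm\mu$, we may replace $L$ by $L(dx_1)$ for any $d$. So we may assume that the direct image of $L$ has generic rank at least $m$, where $2m>K$. Choose a generically injective map to it from a vector bundle $U$ of rank $m$. Apply Lemma \ref{lem:master} with $\Y^\circ=V=L$.

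The equivariant line bundle $\OO(Z_0)$ on $\Y$ restricts to $L\otimes\lambda$ on $Z_0$, and is equivariantly trivial on $Z_\infty$. Give $C'$ the bundle $(L_1,\dots,L_{j-1},f^*\OO(Z_0))$, and let $\xi$ be a value of $\A$ on this family. Then $\xi|_S$ is the class in \eqref{eq:claim}. The Euler class of $U$ has degree $2m>K$. By Lemma \ref{lem:master} c), it is therefore enough to show that all pieces over the other fixed components $Y'$ are good.

A piece in $Z_\infty$ carries a $\Gm^{j-1}$-bundle, so it is good by the first induction. The value of $\A$ on an edge is some $\Sh_\mu$ or $\V_\mu$ evaluated at rational classes, so it is good. It remains to treat the pieces in $Z_0$.

We first claim that, at every point of $Y$, each connected component $D$ of $f^{-1}(Z_\infty)$ contains a component of $C'$ not contracted in $C$. If not, $f$ maps $D$ to a point. A local equation of $Z_\infty$ at that point pulls back to a function on a neighbourhood of $D$ in $C'$ which vanishes exactly on $D$. By the argument principle, all nearby maps meet $Z_\infty$. This is impossible, since $U$ is dense in $Y$.

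Now let $f$ be a fixed point, and let $\mathcal T\subset C'$ be a tree contracted to a point $c\in C$. Call \emph{contact points} the points where $\mathcal T$ meets the uncontracted components. There are at most two contact points and marked points on $\mathcal T$ altogether, and there are two contact points only if $c$ is a node. By the claim, every edge in $\mathcal T$ leads, on its $Z_\infty$ side, to a contact point. Hence a connected component of $f^{-1}(Z_0)\cap\mathcal T$ has at most two special points. By stability it is a single point. So no contracted component maps to $Z_0$. For the same reason, $\mathcal T$ can touch a component lying in $Z_0$ only if $c$ is a node.

It follows that a piece in $Z_0$ is a family of normalized subcurves of the fibres of $C\to S$, marked at special points of those fibres. After an alteration, it is pulled back from a family of the form \eqref{eq:claim} over an alteration of $p(Y')$. By Lemma \ref{lem:master} b), $p(Y')\neq S$ if there is such a piece. So the piece is good by the second induction.
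\end{proof}

\subsection{Proof of Theorem B$'$}
Let $G_+\supset T$ be a Borel subgroup. Conjugation by a regular dominant cocharacter degenerates any $G_+$-bundle, over $\mathbb A^1$, to its associated $T$-bundle. By Proposition \ref{prop:torus}, a projective family is therefore good if its bundle reduces to $G_+$. It is also good if its bundle is pulled back from the base. Indeed, such a bundle reduces to $G_+$ over the associated flag bundle, and pullback to the flag bundle is injective.

For a general family $(C\to S,\E)$ we argue by induction on $\dim S$. We may assume that $S$ is a variety and that the generic fibre is smooth and connected. By Steinberg's theorem \cite{St}, a torsor under a connected linear group over the function field of a curve over an algebraically closed field of characteristic zero is trivial. So, after an alteration of $S$, the flag bundle $\E/G_+\to C$ has a rational section.

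Embed $G/G_+$ in the projective space of a representation, and let $V_0$ be the associated vector bundle on $C$. For a sufficiently ample line bundle $N$ on $C$, the rational section lifts to a non-zero regular section $\sigma$ of $V=V_0\otimes N$. This section takes values in the bundle $\Y^\circ$ of affine cones over $G/G_+$. Apply Lemma \ref{lem:master} with $U=\OO_S\,\sigma$. Give $C'$ the pullback of $\E$, and let $\xi$ be a value of $\A$ on this family. The class $\xi|_S$ does not involve $\lambda$, and the Euler class of $U$ is $\lambda$. By part c) of the lemma, it is again enough to treat the pieces over the other fixed components $Y'$.

On a piece contracted in $C$, and in particular on an edge, the bundle is pulled back from the base. On a piece in $Z_\infty=\E/G_+$, it reduces to $G_+$. These pieces are good. Suppose that there is an uncontracted piece in $Z_0$. By part b), $Y'$ does not dominate $S$. But a fixed divisor in $Y$ contains the limits of an open set of orbits, so it dominates $S$. Hence $\dim Y'\leq\dim Y-2<\dim S$. The action on the piece and its bundle is trivial, so the piece is good by induction. \qed

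\subsection{Shifting by a class of degree two}\label{sec:exp}
Let $\Exp\subset\K[[s]]$ be the subalgebra of exponential polynomials $\sum p_\alpha(s)e^{\alpha s}$. These are the series annihilated by a non-zero polynomial in $\partial_s$. The field $\K$ is algebraically closed and abstractly isomorphic to $\C$, so we may fix a surjective homomorphism $\ex:(\K,+)\to\K^\times$. We define \emph{evaluation at $s=1$} to be the homomorphism of $\K$-algebras
$$\Exp\to\K,\qquad \sum p_\alpha(s)e^{\alpha s}\mapsto\sum p_\alpha(1)\,\ex(\alpha).$$
For an element $a$ of a finite-dimensional commutative $\K$-algebra, the value of $e^{sa}$ at $s=1$ will be written $\ex(a)$. Every unit of such an algebra is of this form.

\begin{prop}\label{prop:exp}
Let $\ell\in H^2(BG)\otimes H_\K^{\mathrm{even}}$ and $\A^s=e^{s\hat\ell}\A^F$. The sphere data of $\A^s$, its product $*_t$, and its values on projective families have coefficients in $\Exp$. Its Seidel representation is $\mu\mapsto e^{s\,\ell(\mu)*}S_\mu$.
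\end{prop}

\begin{proof}
If the bundle is pulled back from the base, then $\hat\ell^{\,j}\A^F$ is a sum of multiples of characteristic classes of degree $2j$. Hence $\A^s$ is polynomial in $s$ in each degree. This applies to $\V_0$ and to $*_t$. It therefore applies to the operator $m(t)$ of $*_t$-multiplication by $\ell(t)$, whose linear term is $\ell(t)*$.

We have $\partial_s\A^s=\hat\ell\A^s$. On the two-pointed sphere, compute the integral defining $\hat\ell$ by localization. At each of the two fixed points, a three-pointed sphere with constant bundle splits off. The tangent weights are $-z$ and $z$, so
\begin{equation}\label{eq:ode}
z\,\partial_s\Sh_\mu=m(t+\mu z)\,\Sh_\mu-\Sh_\mu\,m(t).
\end{equation}
The part of order one in \eqref{eq:ode}, together with \eqref{eq:lin}, gives the Seidel representation.

Let $\Sh^{(k)}$ be the part of $\Sh_\mu$ of order $k$, and assume that the parts of lower order have coefficients in $\Exp$. By \eqref{eq:ode}, $\partial_s\Sh^{(k)}-D\,\Sh^{(k)}$ has coefficients in $\Exp$, where
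$$Dy=z^{-1}\big((\ell(t+\mu z)*)\circ y-y\circ(\ell(t)*)\big).$$
So there is a non-zero polynomial $p$ such that $y=p(\partial_s)\Sh^{(k)}$ satisfies $\partial_sy=Dy$. The Taylor coefficients $D^jy(0)$ all lie in the finite-dimensional space of operator-valued polynomials of order $k$. Hence $y(0)$ is annihilated by a non-zero polynomial in $D$, and $y$ by the same polynomial in $\partial_s$. Thus $\Sh^{(k)}$ has coefficients in $\Exp$.

On trivial bundles $\A^s$ does not depend on $s$. The statement about projective families now follows from Theorem B$'$, with $R=\K[[s]]$ and $R'=\Exp$.
\end{proof}

\section{The product formula}\label{sec:pf}

By \eqref{eq:lin}, the Seidel representation of $\A^F$ is quantum multiplication by the even units $S_\mu(1)$. The group $\pi_1(G)$ is free abelian, and $H^2(BG)$ is its rational dual. We can therefore choose $\ell\in H^2(BG)\otimes H^{\mathrm{even}}_\K$ with
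$$\ex(\ell(\mu))=S_\mu(1)\qquad\text{for all }\mu\in\Gamma.$$
This is the only place where the hypothesis on $\pi_1(G)$ is used.

Let $\A'$ be the value of $e^{-s\hat\ell}\A^F$ at $s=1$. By Proposition \ref{prop:exp}, it is defined on all projective families and has sphere data and a product $*_t$. Evaluation is a ring homomorphism, so these satisfy \eqref{eq:cocycle}--\eqref{eq:lin}. The Seidel representation of $\A'$ is trivial, and $\A'=\A^0$ on trivial bundles.

\begin{prop}\label{prop:normal}
There are series $r$ and $\theta$, vanishing at $t=0$, with $\theta$ having no term of order one, such that $\A'=e^{\hat r+\hat\theta}\A^0$ on all projective families.
\end{prop}

\begin{proof}
Let $\A''=e^{\hat r+\hat\theta}\A^0$ for some such $r$ and $\theta$. We first note the following.

\smallskip
$(\dagger)$ \emph{If $\A'$ and $\A''$ have the same $\Sh_\mu$ and $\V_0$ in orders less than $k$, then they agree in degrees less than $2k$ on all projective families.}
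\smallskip

\noindent Indeed, apply Theorem B$'$ to the theory $(e^{-s\hat\ell}\A^F,\A'')$ over $\K[[s]]\times\K$, with $R'$ the graph of evaluation at $s=1$.

The hypothesis of $(\dagger)$ holds for $k=1$ with $r=\theta=0$. Suppose it holds for some $k\geq1$. We shall add to $r$ a term of order $k$, and to $\theta$ a term of order $k+1$, so that it holds for $k+1$. The proposition then follows from $(\dagger)$ in the limit.

\smallskip
\emph{Step 1: the discrepancy.} Let $c_\mu(t,z)$ be the part of order $k$ of $\Sh'_\mu-\Sh''_\mu$. Both Seidel representations are trivial, so \eqref{eq:cocycle} gives
\begin{equation}\label{eq:c}
c_{\mu+\nu}(t,z)=c_\nu(t+\mu z,z)+c_\mu(t,z).
\end{equation}
In particular $c_{\mu+\nu}(0,1)-c_\mu(0,1)$ is polynomial in $\mu$ for every $\nu$. Hence $c_\mu(0,1)$ is a polynomial function of $\mu$. Put $\phi(t,z)=z^{k+1}c_{t/z}(0,1)$. Then
\begin{equation}\label{eq:phi}
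z\,c_\mu(t,z)=\phi(t+\mu z,z)-\phi(t,z),\qquad\phi(0,z)=0.
\end{equation}
This follows from \eqref{eq:c} when $t\in z\Gamma$, and in general by Zariski density.

We check that $\phi$ is a polynomial. Suppose its term with the lowest power of $z$ is $z^{-j}\phi_j(t)$, with $j\geq1$. This term contributes $z^{1-j}\partial_\mu\phi_j$ to the right side of \eqref{eq:phi}, whereas the left side is divisible by $z$. So $\phi_j$ is constant, and it vanishes because $\phi(0,z)=0$.

Equation \eqref{eq:phi} determines $\phi$ uniquely. Hence $\phi$ is $W$-invariant. By \eqref{eq:adj} we have $c_\mu(t,z)^*=c_\mu(t+\mu z,-z)$, and uniqueness gives $\phi(t,z)^*=\phi(t,-z)$.

By $(\dagger)$, the products $*_t$ of $\A'$ and $\A''$ agree in orders less than $k$. Subtract the parts of order $k$ of the two identities \eqref{eq:lin}. The difference of the two products appears once on each side and cancels, leaving
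$$c_\mu(t,0)(a*b)=c_\mu(t,0)a*b.$$
So $\partial_\mu\phi(t,0)=c_\mu(t,0)$ is a quantum multiplication for every $\mu$, and therefore so is $\phi(t,0)$. We may thus write
$$\phi(t,z)=\vartheta(t)*\;-\;z\,\rho(t,z).$$
Here $\vartheta$ has order $k+1$ and $\rho$ has order $k$. Both are $W$-invariant and vanish at $t=0$, and $\rho(t,z)^*=-\rho(t,-z)$.

\smallskip
\emph{Step 2: correcting $\Sh_\mu$.} Add $\rho$ to $r$ and $\vartheta$ to $\theta$. This does not change $\A''$ in degrees less than $2k$. In degree $2k$ it adds the result of applying $\hat\rho+\hat\vartheta$ to the degree zero part of $\A^0$. On a smooth two-pointed sphere there is no nodal term, and $\hat\rho$ adds
$$\rho(t,z)+\rho(t+\mu z,-z)^*=\rho(t,z)-\rho(t+\mu z,z)$$
to $\Sh''_\mu$. By localization on the sphere, $\hat\vartheta$ adds
$$z^{-1}\big(\vartheta(t+\mu z)-\vartheta(t)\big)*.$$
By \eqref{eq:phi} the sum of these two terms is $c_\mu$. So the series $\Sh_\mu$ now agree in order $k$.

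\smallskip
\emph{Step 3: correcting $\V_0$.} Let $v(t,z)$ be the remaining difference $\V'_0-\V''_0$ in order $k$. It is $W$-invariant, and it vanishes at $t=0$ because the two theories agree on trivial bundles. Add $-z\,v(t,-z)$ to $\theta$. On a two-pointed sphere the class $\psi_3$ is equivariantly trivial, so $\Sh''_\mu$ is unchanged in order $k$. On a one-pointed sphere, $\psi_2$ restricts to $0$ at the marked point. At the other fixed point it restricts to $-z$, and the tangent weight there is $z$. So localization shows that $\V''_0$ changes by $v(t,z)$ in order $k$, as required.
\end{proof}

\subsection{Proof of Theorem A}
Write $\A^s=e^{-s\hat\ell}\A^F$. On a projective family, $\hat\ell^{\,j}$ is computed by pushing forward from resolutions of iterated universal curves, which again carry projective families. So $\hat\ell^{\,j}$ commutes with evaluation, and $\hat\ell^{\,j}\A'$ is the value of $(-\partial_s)^j\A^s$ at $s=1$. It follows that $e^{s'\hat\ell}\A'$ is the exponential polynomial in $s'$ obtained by substituting $1-s'$ for $s$ in $\A^s$. Its value at $s'=1$ is $\A^F$. By Proposition \ref{prop:normal},
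$$\A^F=e^{\hat\ell}\,e^{\hat r+\hat\theta}\A^0$$
on all projective families.

The class $[\Mbar_{g,n}(B,\beta)]^{\vir}$ is a rational combination of images of smooth projective varieties, each carrying a projective family. So the two sides have the same cap product with it. Proposition \ref{prop:geom} completes the proof. \qed

\begin{rem}
Suppose that $g=0$ and that the constraints from $B$ cut the virtual class down to dimension zero. Then only the degree zero part of $\A^F$ contributes. By \eqref{eq:hecke} this part is $(S_\mu a_1*\dots*a_n,1)$, where $\mu$ is the topological type of $E$ on the class $\beta$. This is the shape of the product formula in \cite{H}. The operators $\hat r$ and $\hat\theta$, and the higher terms of $e^{\hat\ell}$, account for the remaining invariants.
\end{rem}

\section{The quantum cohomology of the total space}\label{sec:qh}

\subsection{From stable maps to stable curves}
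Fix $B$ and $E$. An element of $\HH$ can be inserted in $\A$ over $\Mbar_{g,n}(B,\beta)$, its component in $H^*(B)$ being pulled back by the evaluation map. For a theory $\A$ put
$$\Omega^{\A}_{\tau}(\gamma_1,\dots,\gamma_n)=\sum_{\beta,j}\frac{Q^\beta}{j!}\,st_*\Big(\A(\gamma_1,\dots,\gamma_n,\tau,\dots,\tau)\cap[\Mbar_{g,n+j}(B,\beta)]^{\vir}\Big),$$
where $st$ is the map to $\Mbar_{g,n}$. We take $\tau\in\HH\otimes\K[[Q,\bt]]$ with constant term in $H^{\geq4}(B)\otimes H_\K$. The sum is then finite at each order in $(Q,\bt)$, for dimension reasons.

By (T2) and the splitting axiom for $B$, $\Omega^{\A}_\tau$ is a CohFT on $\HH$. By Proposition \ref{prop:geom}, it is $\Omega^P_\tau$ for $\A=\A^F$ and $\Omega^{B\times F}_\tau$ for $\A=\A^0$. The universal curve over $\Mbar_{g,n}(B,\beta)$ is $\Mbar_{g,n+1}(B,\beta)$, and its virtual class is the pullback. Hence $e^{-s\hat\ell}\A^F$ gives $\Omega^P_{\tau-s\ell(E)}$. Evaluating at $s=1$,
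\begin{equation}\label{eq:shift}
\Omega^{\A'}_\tau=\Omega^P_{\tau-\ell(E)}.
\end{equation}

For series $\mathsf r(z)$ and $\mathsf t(z)$ with values in $\End(\HH)$ and $\HH$, let $\hat{\mathsf r}$ and $\hat{\mathsf t}$ be the operators of Section \ref{sec:op} on \emph{stable} curves without a bundle. They use the cotangent classes $\bar\psi_i$ of $\Mbar_{g,n}$. Those with $\mathsf t(0)=0$ generate the action of Givental's group \cite{Te,PPZ}. For constant $\mathsf t$, the operator $\hat{\mathsf t}$ is the derivative in $\tau$ in the direction $\mathsf t$.

Let $\Omega^s_\tau$ be the CohFT attached to $e^{s(\hat r+\hat\theta)}\A^0$, with $r$ and $\theta$ as in Proposition \ref{prop:normal}. At each order it is polynomial in $s$.

\begin{lem}\label{lem:convert}
There are series $\mathsf r(z)$ and $\mathsf t(z)$, depending on $s$ and $\tau$, such that
$$\partial_s\Omega^s_\tau=(\hat{\mathsf r}+\hat{\mathsf t})\,\Omega^s_\tau.$$
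At $Q=0$ they are sums of terms which are $H^*(B)$-multilinear in $\tau$ and in one coefficient of $r$ or $\theta$. At $Q=\tau=0$ they are $r$ and $\theta$.
\end{lem}

\begin{proof}
We apply $\hat r+\hat\theta$ on $\Mbar_{g,n+j}(B,\beta)$ and sort the terms. Those in which $r$ acts at one of the first $n$ markings insert a series in $\psi$ at that marking. Those in which $r$ acts on $\tau$, and those coming from $\theta$, insert a series in $\psi$ at an additional point which is then forgotten.

For the nodal term, use the splitting axiom and (T2). If the node survives in $\Mbar_{g,n}$, we get the pushforward from a boundary divisor of a series in $\psi$ and $\psi'$ inserted at the node. Otherwise one side of the node has genus zero and carries at most one of the first $n$ markings. Integrating over that side gives an insertion at that marking, or at an additional point if it carries none.

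Next we replace $\psi$ by $\bar\psi$, as in \cite{KM2}. We have $\psi_i=\bar\psi_i+D_i$, where $D_i$ is the virtual divisor on which a genus zero curve containing $x_i$ and no other retained marking splits off. Therefore
$$\psi_i^k=\bar\psi_i^k+\sum_{a+b=k-1}\psi_i^a\,\bar\psi_i^b\,D_i.$$
Integrating over the part that splits off converts each insertion into a series in $\bar\psi$.

We find that $\partial_s\Omega^s_\tau$ has the form of $(\hat{\mathsf r}+\hat{\mathsf t})\Omega^s_\tau$, except that its nodal term is the sum of $\frac12\iota_*$ of some symmetric series $\mathsf e(\bar\psi,\bar\psi')\in\HH\otimes\HH[[\bar\psi,\bar\psi']]$. The series $\mathsf r$, $\mathsf t$ and $\mathsf e$ are built from $r$, $\theta$ and genus zero integrals, and do not depend on $(g,n)$. For $\beta=0$ these integrals are over $B\times\Mbar_{0,k}$. This gives the statements about $Q=0$.

It remains to show that
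$$\epsilon=\big(\mathsf r(\bar\psi)\otimes1+1\otimes\mathsf r(\bar\psi')\big)\Delta_{\HH}+(\bar\psi+\bar\psi')\,\mathsf e$$
vanishes. Differentiate the gluing axiom of $\Omega^s_\tau$ in $s$. The calculation in Lemma \ref{lem:exp} shows that inserting $\epsilon$ at a node gives zero. The Frobenius algebra of $\Omega^s_\tau$ has a unit, since it is a topologically nilpotent deformation of $H^*(B)\otimes QH^*(F)$. Take a divisor $\Mbar_{0,N}\times\Mbar_{0,N}$, and on each side insert one arbitrary class and otherwise this unit. For large $N$, the monomials in $\bar\psi$ and $\bar\psi'$ of a given degree are linearly independent. So the lowest homogeneous part of $\epsilon$ vanishes, and $\epsilon=0$.
\end{proof}

\subsection{Proof of Theorem C}
We solve the equation
$$\partial_s\tau_s=-\mathsf t(0)\big|_{(s,\tau_s)},\qquad\tau_0=\bt.$$
Work first modulo $(Q,\bt)$. By Lemma \ref{lem:convert}, the term on the right which is independent of $\tau_s$ is $-\theta(t,0)$. It lies in $H^{\geq4}(B)\otimes H_\K$, because $\theta$ has no term of order one. Every other term contains a coefficient of $r$ or $\theta$, and so strictly raises the degree in $H^*(B)$. The equation is therefore triangular. It has a solution in $H^{\geq4}(B)\otimes H_\K$ which is polynomial in $s$.

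At each higher order in $(Q,\bt)$ we obtain an inhomogeneous linear equation. Its linear part again raises the degree in $H^*(B)$, so it too has a polynomial solution. For the same reason the Jacobian of $\tau'=\tau_1$ is unipotent at $Q=\bt=0$.

By Lemma \ref{lem:convert}, the CohFTs $\Omega^s=\Omega^s_{\tau_s}$ satisfy
\begin{equation}\label{eq:flow}
\partial_s\Omega^s=(\hat{\mathsf r}_s+\hat{\mathsf t}_s)\,\Omega^s,\qquad\mathsf t_s(0)=0.
\end{equation}
Modulo $(Q,\bt)$, the series $\mathsf r_s$ and $\mathsf t_s$ have coefficients in $H^{>0}(B)$. They are thus topologically nilpotent, and \eqref{eq:flow} integrates to an element of Givental's group. This element carries $\Omega^0=\Omega^{B\times F}_{\bt}$ to $\Omega^1$. By Proposition \ref{prop:normal} and \eqref{eq:shift}, $\Omega^1=\Omega^P_{\tau'-\ell(E)}$.

Finally, let $\cdot_s$ be the product of $\Omega^s$. Let $\varphi_s$ be the sum of $\mathsf r_s(0)$ and multiplication by the coefficient of $z$ in $\mathsf t_s$. Since $\bar\psi_4$ has degree one on $\Mbar_{0,4}$, the case $(g,n)=(0,3)$ of \eqref{eq:flow} reads
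$$\partial_s(a\cdot_sb)=\varphi_sa\cdot_sb+a\cdot_s\varphi_sb-\varphi_s(a\cdot_sb).$$
The flow of $-\varphi_s$ is therefore an isomorphism from $\cdot_0$ to $\cdot_s$. \qed

\subsection{An example}
Let $G=GL_m$ and $F=\PP^{m-1}$, so that $P=\PP(V)$ for a vector bundle $V$ on $B$, which need not split. Then $QH^*(F)=\K[h]/(h^m-q^c)$, where $c$ is the $\omega$-degree of a line. One generator of $\pi_1(G)$ acts by a non-zero scalar multiple of $h$ \cite{Se}. The algebra splits into $m$ fields, on which $h$ takes the values $e^{2\pi ij/m}q^{c/m}$. Up to a sign and a common scalar, $\ell(E)$ is therefore $c_1(V)$ times a logarithm of these values. Terms of this form appear in the change of variables of \cite{IK}. Part 3) of the Corollary says that, after the shift by $\tau$, the theory of $\PP(V)$ is Givental equivalent to $m$ copies of the theory of $B$ in all genera.

Theorems A and C apply equally to fibres with odd cohomology or with non-semisimple quantum cohomology, and to actions with non-isolated fixed points. For such fibres the theory of $B\times F$ takes the place of the sum of copies of the theory of $B$.

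\begin{thebibliography}{BHPSS}

\bibitem[BHPSS]{BHPSS} Y.~Bae, D.~Holmes, R.~Pandharipande, J.~Schmitt and R.~Schwarz, \emph{Pixton's formula and Abel--Jacobi theory on the Picard stack}, Acta Math. 230 (2023).

\bibitem[BPX]{BPX} S.~Bai, D.~Pomerleano and G.~Xu, \emph{Cohomological splitting over rationally connected bases}, arXiv:2406.00931.

\bibitem[Be1]{Be1} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).

\bibitem[Be2]{Be2} K.~Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).

\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem[Br]{Br} J.~Brown, \emph{Gromov--Witten invariants of toric fibrations}, Int. Math. Res. Not. (2014).

\bibitem[CG]{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

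\bibitem[CGT]{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).

\bibitem[Co]{Co} K.~Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006).

\bibitem[DS]{DS} V.~Drinfeld and C.~Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).

\bibitem[Fa]{Fa} H.~Fan, \emph{Chern classes and Gromov--Witten theory of projective bundles}, Amer. J. Math. 143 (2021).

\bibitem[FTT]{FTT} E.~Frenkel, C.~Teleman and A.~J.~Tolland, \emph{Gromov--Witten gauge theory}, Adv. Math. 288 (2016).

\bibitem[Gi]{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

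\bibitem[H]{H} C.~Hyvrier, \emph{A product formula for Gromov--Witten invariants}, J. Symplectic Geom. 10 (2012); arXiv:0904.1492.

\bibitem[Ir]{Ir} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem[IK]{IK} H.~Iritani and Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem[JPPZ]{JPPZ} F.~Janda, R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Double ramification cycles with target varieties}, J. Topol. 13 (2020).

\bibitem[Kh]{Kh} A.~A.~Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem[KM1]{KM1} M.~Kontsevich and Yu.~Manin, \emph{Quantum cohomology of a product}, with an appendix by R.~Kaufmann, Invent. Math. 124 (1996).

\bibitem[KM2]{KM2} M.~Kontsevich and Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

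\bibitem[Ko]{Ko} Y.~Koto, \emph{A mirror theorem for non-split toric bundles}, arXiv:2310.09888.

\bibitem[LM]{LM} F.~Lalonde and D.~McDuff, \emph{Symplectic structures on fiber bundles}, Topology 42 (2003).

\bibitem[LLW]{LLW} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Invariance of quantum rings under ordinary flops II: a quantum Leray--Hirsch theorem}, Algebr. Geom. 3 (2016).

\bibitem[Ma]{Ma} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem[MP]{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006).

\bibitem[Oh]{Oh} J.~Oh, \emph{Quasimaps to GIT fiber bundles and applications}, Forum Math. Sigma 9 (2021).

\bibitem[PPZ]{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[RT]{RT} Y.~Ruan and G.~Tian, \emph{A mathematical theory of quantum cohomology}, J. Differential Geom. 42 (1995).

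\bibitem[Se]{Se} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[St]{St} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem[Te]{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\end{thebibliography}

\end{document}
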